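\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\E}{\mathbf E}
\newcommand{\cov}{\mathbf{Cov}}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
\newcommand{\sV}{\mathsf V}
\newcommand{\sF}{\mathsf F}
\newcommand{\sW}{\mathsf W}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}

\title{Failure of the Eulerian Hydrodynamic Limit beyond Shocks\\
for Systems with Several Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
T\'oth and Valk\'o derived the Euler equations, up to the first shock, for
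a general class of one-dimensional particle systems with several
conservation laws and product stationary measures. We show that their
theorem does not extend past shocks. We construct a model of their class
and a smooth initial profile for which the empirical densities converge to
a deterministic limit that is \emph{not a weak solution of the Euler
equations}. In a cone of space-time, the true current of one conserved
quantity is the negative of its Euler current. The cause is a breakdown of
local equilibrium: a shock emits oscillations of wavelength $N^{2/3}$,
which survive on the Euler time scale. A second model, with the same flux
and entropy, does obey the equations from the same data. We also prove that
no algorithm decides whether the Euler equations hold after shocks, and we
give a six-state model with two conservation laws whose hydrodynamic limit
is random.
\end{abstract}

\section{Introduction}

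We study the Eulerian hydrodynamic limit of one-dimensional particle
systems with several conservation laws after shocks have formed. T\'oth and
Valk\'o \cite{tv} singled out a class of such systems. They have finitely
many states per site, translation invariant nearest neighbour moves, no
hidden conserved quantities, and product stationary measures. Their
macroscopic fluxes obey Onsager type relations, so the Euler equations are
hyperbolic and have a convex entropy. By Yau's method \cite{yau}, these
equations govern the densities while the solution is smooth. The main
question left open is whether they continue to do so afterwards, in the
weak sense.

The evidence has pointed to a positive answer. For attractive systems with
one conservation law the limit is the entropy solution at all times
\cite{rost,rez}. Fritz and T\'oth \cite{ft} proved that the limit points of
the three-state model of \cite{tv} are weak entropy solutions, after adding
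a stirring of diverging intensity. Weak solutions are routinely used to
describe driven systems with several species, see \cite{cz,sz}. The
difficulties usually discussed are how to prove compactness, and how to
select the right weak solution, for which one entropy inequality need not
suffice \cite{krupa}.

We prove that for the class of \cite{tv} the answer is negative: \emph{the
limit can exist without being a weak solution at all}. The failure cannot
be detected from the flux and the entropy, and it cannot be decided by any
algorithm that is given the rates. Already with two conservation laws the
law of large numbers can fail. In all our examples the rates do not depend
on the size of the system, and the initial law is exactly the product
measure of a smooth profile.

The starting point is that the conditions of \cite{tv} leave great freedom
at a sharp interface between two phases. Any conservative local rule can be
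prescribed there. The conditions are then restored by adjusting the rates
of pairs which never occur at the interface. We use this freedom to let a
shock assemble a clock, whose period at time $t$ is of order $t^{2/3}$. The
clock colours a stream of particles in stripes. On the Euler time scale $N$
the stripes are too narrow to be seen, and too wide to be mixed by
diffusion. The Euler flux is computed as if they were mixed, and so it is
wrong.

Several ingredients have precedents. A defect written into the rates can
block an exclusion process \cite{jl}, whereas ours is produced by
translation invariant dynamics. Nonclassical shocks are known to depend on
small-scale structure \cite{lefloch}. Linearly degenerate fields carry
oscillations, which are described by measure-valued solutions
\cite{serre,diperna}. Machines have been built into lattice models to
obtain counterexamples and undecidability in other problems
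\cite{gacs,cpw}.

Our initial profiles take values on the boundary of the set of densities,
as the usual step profile of the exclusion process does. The construction
uses this essentially. We do not settle the problem for data in the
interior of that set, nor for strictly hyperbolic, genuinely nonlinear
systems.

In section \ref{s:models} we recall the class of models. In section
\ref{s:results} we state the main results. Section \ref{s:examples}
contains the constructions and section \ref{s:proof} the proofs. In section
\ref{s:undec} we extend the main construction and obtain undecidability.

\section{Microscopic models}\label{s:models}

\subsection{State space, conserved quantities}

The local state space $S$ is a finite set, whose elements we call
\emph{letters}. Configurations are words $(\omega_j)_{j\in\Z/N\Z}$. The
conserved quantities are the components of a map $\xi:S\to\Z^n$. Together
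with the constant $1$ they are linearly independent. For a pair $p=(a,b)$
we write $\bar p=(b,a)$ and $\xi(p)=\xi(a)+\xi(b)$. The level sets of $\xi$
in $S^2$ are called \emph{fibres}.

\subsection{Rate function}

A pair $p=(\omega_j,\omega_{j+1})$ is replaced by $q$ at rate $r(p,q)$. Put
$R(p)=\sum_q r(p,q)$. We require the following.
\begin{enumerate}[(A)]
\item If $r(p,q)>0$, then $\xi(p)=\xi(q)$.
\item For every $N\ge2$, the process is irreducible on each level set of
$\sum_j\xi(\omega_j)$.
\item $r(p,q)=r(\bar q,\bar p)$.
\item There is a \emph{potential} $g:S\to\R$ such that
$R(a,b)-R(b,a)=g(a)-g(b)$.
\end{enumerate}
These are conditions (A)--(D) of \cite{tv}, with the uniform measure on $S$
as the reference measure $\pi$. The cyclic identity which is condition (D)
there is equivalent to the existence of $g$.

By (C), the total rate into $p$ is $R(\bar p)$. By (D), the differences
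between the rates into and out of the pairs of a configuration sum to zero
around the torus. Hence the uniform measure is stationary. We shall check
(B) by the following criterion.

\begin{lemma}\label{l:irred}
Assume (A), (C), (D) and the following two conditions.
\begin{enumerate}[({B}1)]
\item The moves connect every fibre, if their direction is ignored.
\item Any two words of the same length, at least $2$, and with the same
total of $\xi$, can be transformed into each other by repeatedly replacing
two letters, not necessarily adjacent, by two letters with the same sum.
\end{enumerate}
Then (B) holds.
\end{lemma}

\begin{proof}
Ignore directions. Since $p$ and $\bar p$ lie in the same fibre, (B1)
allows us to permute the letters. So any two letters can be made adjacent,
replaced, and put back. By (B2) each level set is connected. A finite chain
with a strictly positive stationary measure has no transient states, so its
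connected components are irreducible.
\end{proof}

\noindent{\bf Remarks:}
\begin{enumerate}[(1)]
\item The proof gives connectedness on segments too. This is the form of
irreducibility used in the one-block estimate.
\item Condition (B2) holds if $\xi$ maps $S$ onto the lattice points of a
box: move units one at a time. It is preserved by taking products of
alphabets. It is also preserved by adding one letter whose number is a new
conserved quantity.
\end{enumerate}

\subsection{Stationary measures, fluxes}

Let $\mathcal P$ be the convex hull of $\xi(S)$. For $u\in\mathcal P$, let
$\pi_u$ be the probability measure on $S$ of largest Shannon entropy under
which $\xi$ has mean $u$. In the interior of $\mathcal P$ these are the
measures proportional to $e^{\theta\cdot\xi}$ used in \cite{tv}. The map
$u\mapsto\pi_u$ is continuous on all of $\mathcal P$ \cite{bn}. The product
measures with marginals $\pi_u$ are stationary.

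The flux $\Phi(u)$ is the mean current of $\xi$ across a bond in this
stationary state. Since $\pi_u\otimes\pi_u$ is constant on fibres, (C) and
(D) give
\begin{equation}\label{e:flux}
\Phi(u)=\sum_{a,b}\pi_u(a)\pi_u(b)\,\xi(b)\big(R(b,a)-R(a,b)\big)
=\cov_{\pi_u}(\xi,g).
\end{equation}
Thus $\Phi=\nabla_\theta\,\E_{\pi_u}g$, which is the Onsager relation of
\cite{tv}. In particular the flux and the thermodynamic entropy depend only
on $S$, $\xi$ and $g$.

\section{The hydrodynamic limit}\label{s:results}

\subsection{Notations}

The Euler equations of the model are
\begin{equation}\label{e:euler}
\pt u+\px\Phi(u)=0,\qquad x\in\T=\R/\Z .
\end{equation}
A weak solution is a $\mathcal P$-valued solution in the sense of
distributions. No entropy condition is imposed.

Given a profile $u_0:\T\to\mathcal P$, we start the process from the
product measure with marginals $\pi_{u_0(j/N)}$. We call a deterministic
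function $u$ the \emph{hydrodynamic limit} on $[0,T]$ if
\[
\frac1N\sum_j\varphi(j/N)\,\xi(\omega_j(Nt))\longrightarrow
\int_\T\varphi(x)u(t,x)\,dx
\]
in probability, for every $t\le T$ and every continuous $\varphi$.

\subsection{The main results}

\begin{theorem}\label{t:main}
There are a model satisfying (A)--(D) with $n=11$, a $C^\infty$ profile
$u_0$, a point $x_0$ and times $0<t_2<T$, such that the hydrodynamic limit
$u$ exists on $[0,T]$ and the following hold.
\begin{enumerate}[(i)]
\item The function $u$ is a smooth solution of (\ref{e:euler}) for small
$t$, and a weak solution for $t<t_2$.
\item In the cone $\mathcal C=\{(t,x):t_2<t<T,\ |x-x_0|<t-t_2\}$, one of
the conserved quantities, $\eta$, has density
\begin{equation}\label{e:fan}
\rho(t,x)=\frac12\Big(1-\frac{x-x_0}{t-t_2}\Big),
\end{equation}
so that $\pt\rho+\px\big(\rho(1-\rho)\big)=0$. Its Euler flux, however, is
\[
\Phi_\eta(u)=-\rho(1-\rho)\qquad\text{almost everywhere in }\mathcal C .
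\]
Hence $u$ is not a weak solution of (\ref{e:euler}) in any nonempty open
subset of $\mathcal C$.
\item There is a second rate function satisfying (A)--(D), with the same
$S$, $\xi$ and $g$, whose hydrodynamic limit from $u_0$ exists and is a
weak solution on all of $[0,T]$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark:}
What fails is local equilibrium at the macroscopic density. Almost
everywhere in $\mathcal C$ the measure $\pi_{u(t,x)}$ charges certain
letters which, with probability tending to one, never occur at any site up
to time $NT$.

\begin{theorem}\label{t:random}
There are a model satisfying (A)--(D) with six letters and two conserved
quantities $m$ and $\eta$, a $C^\infty$ profile and a time $T$, such that
the empirical measure of $\eta$ at time $NT$ converges in distribution to a
random limit. This limit takes two different values, each with probability
$1/2$.
\end{theorem}

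\section{Examples}\label{s:examples}

\subsection{A model with $|S|=6$}\label{ss:six}

The letters are $(m,\eta)\in\{0,1,2\}\times\{0,1\}$, and both coordinates
are conserved. On the bond $(j,j+1)$ there are three kinds of moves.
\begin{enumerate}[(1)]
\item If $m_j>0$ and $m_{j+1}<2$, one unit of $m$ moves to the right at
rate $1$.
\item If $(\eta_j,\eta_{j+1})=(1,0)$, these two values are exchanged at
rate $1$, unless $\{m_j,m_{j+1}\}=\{0,2\}$.
\item If $(m_j,m_{j+1})=(2,0)$, the two whole letters are exchanged at rate
$1+\eta_j-\eta_{j+1}$.
\end{enumerate}
The map $(p,q)\mapsto(\bar q,\bar p)$ preserves the moves of the first
kind and those of the second kind, and it fixes each move of the third
kind. This gives (C). Condition (D) holds with $g=m+\eta$. Indeed, if
$(m_j,m_{j+1})=(2,0)$, the total rate is $2+\eta_j-\eta_{j+1}$ and the
reversed pair has no moves. If $\{m_j,m_{j+1}\}\ne\{0,2\}$, the two
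coordinates contribute separately. Moves (1) and (2) connect every fibre,
so Lemma \ref{l:irred} gives (B).

By (\ref{e:flux}), the Euler equations are two uncoupled scalar laws. The
one for $\eta$ is $\pt\rho+\px(\rho(1-\rho))=0$.

\subsection{Completing a table of rates}

Let $h:S\to\Z$ be a function, called the \emph{rank}. A pair $(a,b)$ is an
\emph{ascent} if $h(a)<h(b)$. The next lemma says that the dynamics of
ascents can be prescribed at will.

\begin{lemma}\label{l:complete}
Suppose that some fibres, consisting only of pairs of letters of equal
rank, are designated as \emph{bulk} fibres. Let rates $r_0(p,\cdot)$ be
given for all bulk pairs and all ascents $p$, and assume:
\begin{enumerate}[(a)]
\item on the bulk fibres, $r_0$ satisfies (A), (B1), (C), and (D) with a
potential $g_0:S\to\R$;
\item every move from an ascent leads to an ascent in the same fibre.
\end{enumerate}
Then, for every sufficiently large $K$, there is a rate function $r$ which
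satisfies (A), (B1), (C), and (D) with $g=g_0+Kh$, and for which
$r(p,\cdot)=r_0(p,\cdot)$ whenever $p$ is a bulk pair or an ascent.
\end{lemma}

\begin{proof}
On bulk fibres take $r=r_0$. On any other fibre we construct a symmetric
nonnegative matrix $s$ and put $r(p,q)=s(p,\bar q)$. Symmetry of $s$ is
then condition (C), and $R(p)$ is the sum of row $p$ of $s$.

For an ascent $p$, set $s(p,q)=s(q,p)=r_0(p,\bar q)$. This is consistent:
if $q$ is also an ascent, both prescriptions give $0$, by (b). If $p\ne q$
and neither is an ascent, set $s(p,q)=1$.

It remains to choose $s(p,p)$ when $p$ is not an ascent. Condition (D) is
one equation for each set $\{p,\bar p\}$ with $p\ne\bar p$, and different
equations involve different diagonal entries. If $p=(a,b)$ is an ascent,
the equation is
\[
R(\bar p)=R(p)+g_0(b)-g_0(a)+K\big(h(b)-h(a)\big).
\]
It determines $s(\bar p,\bar p)$, which is positive for large $K$. If
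neither $p$ nor $\bar p$ is an ascent, only the difference of their
diagonal entries is prescribed, and we take both positive. If $p=\bar p$,
take $s(p,p)=1$.

Now every $p$ is joined to $\bar p$, and at least one of the two is not an
ascent. If $p$ and $q$ are not ascents, then $r(p,\bar q)>0$. Hence the
fibre is connected.
\end{proof}

If $r_0$, $g_0$ and $K$ are integer valued, the construction is effective
and can be carried out with integer rates.

\subsection{A model with eleven conservation laws}\label{ss:main}

The model has a transport layer, a clock layer and two signals. For each
layer we give its letters, conserved quantities, rank, potential $g_0$,
bulk moves and moves at ascents. \emph{All listed moves have rate $1$.}

\medskip\noindent{\bf The transport layer.}
Its alphabet $S_1$ consists of the ten triples $(\mu,\eta,c)$ with
$\mu,\eta\in\{0,1\}$ and
\[
c=(c_1,c_2)\in
\begin{cases}
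\{0,1\}^2&\text{if }\mu=\eta=1,\\
\{0,-1\}^2&\text{if }\mu=\eta=0,\\
\{(0,0)\}&\text{if }\mu\ne\eta .
\end{cases}
\]
All four coordinates are conserved. We call $\mu$ the medium, $\eta=1$ a
particle, $\eta=0$ a hole, and $c$ the colour. The rank is $\mu$, and
\begin{equation}\label{e:g0}
g_0=\eta+32\,(1-2\eta)\,c_1c_2 .
\end{equation}
A pair is bulk if its letters have the same medium and, for some $i$, both
have $c_i=0$. These pairs form a union of fibres, since $c_i$ has a fixed
sign in each medium. There are two bulk moves. A particle followed by a
hole is exchanged with it, and two different letters with the same $\eta$
are exchanged. In both cases whole letters are exchanged. Hypothesis (a) of
Lemma \ref{l:complete} holds, because $g_0=\eta$ on the letters involved.

There is one move at an ascent:
\begin{equation}\label{e:gate}
\big((0,1,0),\,(1,0,0)\big)\longrightarrow\big((0,0,-c),\,(1,1,c)\big).
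\end{equation}
It is allowed only if the clock layer has an open gate, defined below, at
the left site. The colour $c$ is $(1,0)$, $(0,0)$, $(0,1)$, $(0,0)$ when
the dial of that gate shows $0,1,2,3$, respectively.

To check (B2), replace $(0,1,0),(1,0,0)$ by $(0,0,0),(1,1,0)$ as long as
possible. The totals then determine the number of letters of each type
$(\mu,\eta)$. With the types fixed, units of $c_1$ and $c_2$ can be moved
one at a time.

\medskip\noindent{\bf The clock layer.}
A letter of its alphabet $S_2$ has a level in $\{0,1,2\}$ and carries a set
$C\subset\{\al,\be,\ga\}$ of \emph{tokens}. The level and the three token
numbers are conserved. Their values fill a box, so (B2) holds. For each $C$
there are the following letters.
\[
\begin{array}{l|c|l}
\text{letter}&\text{level}&\text{rank}\\\hline
\sL_C&0&0\\
\text{gates }\sG_C&1&1\\
\text{walls }\sM_C,\ \sM'_C&1&3\\
\sR_C&2&2\text{ if }|C|\le1,\quad 4\text{ if }|C|\ge2
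\end{array}
\]
A gate is in addition \emph{shut} or \emph{open}, and has a \emph{dial}
with values in $\Z/4\Z$. We put
$g_0(\sL_C)=\mathbf 1_{\al\in C}-\mathbf 1_{\be\in C}-\mathbf 1_{\ga\in C}$
and $g_0(\sR_{\al\be\ga})=1$. On all other letters $g_0=0$.

There are three kinds of bulk pairs. Each kind is a union of fibres and
satisfies hypothesis (a).
\begin{itemize}
\item Two letters $\sL$. Tokens $\al$ jump to the right, and tokens $\be$
and $\ga$ to the left, each type with its own exclusion rule.
\item Two letters $\sR$ with at most one token between them. The token
jumps in either direction.
\item Two letters from $\{\sR_{\be\ga},\sR_{\al\be\ga}\}$. Tokens $\al$
jump to the right, with exclusion.
\end{itemize}
The moves at ascents are as follows, where $e$ stands for $\be$ or $\ga$.
\[
\begin{array}{lrcll}
\text{(c1)}&(\sL_\al,\sR_{\be\ga})&\to&(\sG_{\be\ga},\sM_\al)
 &\text{the gate is shut, with dial }0\\
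\text{(c2)}&(\sL_\al,\sG_{\be\ga})&\to&(\sL_{\al\be\ga},\sG_\emptyset)\\
\text{(c3)}&(\sM_\al,\sR_{\be\ga})&\to&(\sR_\emptyset,\sM_{\al\be\ga})\\
\text{(c4)}&(\sM_{C\cup\{\al\}},\sR_{\be\ga})&\to&(\sM'_C,\sR_{\al\be\ga})
 &\emptyset\ne C\subset\{\be,\ga\}\\
\text{(c5)}&(\sR_\emptyset,\sM'_{\be\ga})&\to&(\sR_\be,\sM_\ga)\\
\text{(c6)}&(\sR_\emptyset,\sM'_e)&\to&(\sR_e,\sM_\emptyset)\\
\text{(c7)}&(\sG_\emptyset,\sR_e)&\to&(\sG_e,\sR_\emptyset)
 &\text{the dial advances by }1\\
\text{(c8)}&(\sL_\al,\sG_e)&\to&(\sL_e,\sG_\al)\\
\text{(c9)}&(\sG_\al,\sR_\emptyset)&\to&(\sG_\emptyset,\sR_\al)\\
\text{(c10)}&(\sR_\al,\sM_C)&\to&(\sR_\emptyset,\sM_{C\cup\{\al\}})
 &C=\emptyset,\ \{\be\}\text{ or }\{\ga\}
\end{array}
\]
There is one more move, (c11): a shut gate at the left site of an ascent
becomes open. Apart from what is stated, no move changes the dial of a gate
or whether it is open. We call (c7) a \emph{tick}.

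\medskip\noindent{\bf The signals and the full model.}
The signals $z_1,z_2\in\{0,1\}$ are exclusion variables whose particles
jump to the right. Move (c1) is allowed only if $z_1=1$ at the left site,
and (c11) only if $z_2=1$ there. We add an empty state $\sV$ and put
\[
S=\big(\{\sV\}\cup(S_1\times S_2)\big)\times\{0,1\}^2 .
\]
The conserved quantities are the eight of the two layers, which vanish on
$\sV$, the indicator of $\sV$, and $z_1,z_2$. Together with $1$ they are
linearly independent. Condition (B2) holds by the remarks after Lemma
\ref{l:irred}. On $\sV$ we set $h=0$ and $g_0=z_1+z_2$. Otherwise $h$ is
$1$ plus the ranks of the two layers, and $g_0$ is $z_1+z_2$ plus their
potentials.

Call a pair \emph{regular} if its left site is empty, or if neither site is
empty and in each layer it is a bulk pair or an ascent. In a regular pair
the signals jump and, if neither site is empty, each layer makes the moves
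listed above.

The regular pairs of equal rank form the bulk fibres. On them the layers
and signals move independently, so hypothesis (a) holds. All other regular
pairs are ascents, and their moves lead to regular ascents. Ascents which
are not regular are given no moves. Lemmas \ref{l:complete} and
\ref{l:irred}, with a large integer $K$, now give a model satisfying
(A)--(D).

The second model of Theorem \ref{t:main} is obtained by always taking $c=0$
in (\ref{e:gate}). We choose the same $K$ for both.

\section{Proofs}\label{s:proof}

We first collect some facts on exclusion processes and prove Theorem
\ref{t:random}. We then follow the main model through three stages: a step
forms, a clock starts, and stripes are emitted.

``With high probability'' means with probability tending to $1$ as
$N\to\infty$. At each stage the process coincides with a simpler one up to
a stopping time. The estimates are made for the simpler process. They show
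that the stopping time exceeds $NT$ with high probability.

\subsection{Exclusion processes}

We use two known facts on the totally asymmetric simple exclusion process
(TASEP) on $\Z$.
\begin{enumerate}[(E1)]
\item Let the jump rate be $v$, and let the initial empirical densities
converge in probability to a profile. Then the empirical densities at time
$Nt$ converge in probability to the entropy solution of
$\pt\rho+v\,\px(\rho(1-\rho))=0$ with that initial profile
\cite{rost,rez,sep}.
\item Let the rate be $1$, and let exactly the sites $j\le0$ be occupied
initially. Then the number $J(t)$ of jumps across the bond $(0,1)$ up to
time $t$ satisfies $J(t)=t/4+O(\sqrt t)$ almost surely.
\end{enumerate}
For (E2), the time of the $k$th jump has the law of the largest eigenvalue
of a $k\times k$ complex Wishart matrix \cite[Proposition 1.4]{joh}. By
\cite[Theorem 2]{lr}, it differs from $4k$ by more than $\sqrt k$ with
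probability at most $C\exp(-k^{1/4}/C)$. Now apply the Borel--Cantelli
lemma.

Fact (E1) also covers a TASEP stopped by an impassable bond: fill all sites
beyond that bond. If the support of the initial profile ends at $y$, then
by the Hopf--Lax formula the support of the unobstructed solution ends at
$y+vt$.

\begin{lemma}\label{l:sort}
Consider a process on $\{0,1,2\}^\ell$ in which every move carries one or
two units from a site to its right neighbour. Suppose that each bond with
$m_j>0$ and $m_{j+1}<2$ makes a move at rate at least $1$. Then, except
with probability at most $\ell e^{-0.9\ell}$, all the mass is packed at the
right end at time $10\ell$.
\end{lemma}

\begin{proof}
Let $H_j=m_1+\dots+m_j$. Call bond $j$ unfinished if $H_j$ exceeds its
packed value $\max(0,H_\ell-2(\ell-j))$. Give such a bond the weight
$4^{H_j-j}$, and let $Z$ be the total weight.

If an unfinished bond cannot move, then $m_j=0$ or $m_{j+1}=2$. In the
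first case bond $j-1$, and in the second case bond $j+1$, is unfinished and
has four times the weight. So the bonds which cannot move have total weight
at most $Z/2$. A move removes at least three quarters of the weight of its
bond. Therefore $\E Z(t)\le\ell\,4^\ell e^{-3t/8}$. Since $Z\ge4^{-\ell}$
until the mass is packed, the claim follows.
\end{proof}

The lemma applies to a TASEP of rate at least $1$, by counting each
particle as two units.

\subsection{The initial profiles and the six-state model}\label{ss:prof}

Identify $\T$ with $(-\frac12,\frac12]$. Given $\kappa\ge1$, put
\[
\eps=10^{-5}\kappa^{-2},\qquad d=12\kappa\eps,\qquad x_0=\eps/2,
\]
\[
t_1=40d,\qquad t_2=t_1+d/8,\qquad T=t_1+d/4 .
\]
Then $\kappa T<1/100$. Fix smooth functions $w,f:\T\to[0,1]$ such that
\begin{itemize}
\item $w$ is supported in $[0,\frac13]$, equals $1$ on $[\eps,\frac14]$,
and satisfies $\int_0^\eps w=\eps/2$;
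\item $f$ has support $[-2d,-d]$ and integral $d/2$.
\end{itemize}
Disturbances from the decreasing part of $w$ will spread at speed at most
$\kappa$. By comparison with a Poisson process, with high probability they
stay in the macroscopic interval $[\frac15,\frac25]$ up to time $NT$.
Everything else takes place in $[-2T,2T]$.

\begin{proof}[Proof of Theorem \ref{t:random}]
Use the model of subsection \ref{ss:six} and $\kappa=2$. Give $m$ the
density $2w$ and $\eta$ the density $f$. With high probability no
$\eta$-particle reaches the origin before time $11\eps N$. By Lemma
\ref{l:sort}, the $m$-configuration in $[0,\eps N]$ is by then
\[
0\cdots0\,2\cdots2\qquad\text{or}\qquad0\cdots0\,1\,2\cdots2,
\]
according as its total is even or odd. It does not change afterwards. The
interface is at $Nx_0+o(N)$. The initial total is a sum of independent
variables, and $|\E(-1)^{m_j}|$ is bounded away from $1$ for a positive
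fraction of them. So each parity has limiting probability $1/2$.

In the odd case, $\eta$ evolves as a TASEP of rate $1$. In the even case it
evolves as a TASEP stopped at the interface. Both have deterministic limits
by (E1). Since $T>d+x_0$, the first limit has mass to the right of $x_0$ at
time $T$. The second has none.
\end{proof}

\subsection{Formation of a step}\label{ss:step}

We turn to the model of subsection \ref{ss:main}. Consider the two states
\[
\sF=\big((0,1,0),\sL_\al\big),\qquad\sW=\big((1,0,0),\sR_{\be\ga}\big).
\]
In the absence of signals, the fibre of $(\sF,\sV)$ consists of this pair
and of $(\sV,\sF)$, which has no moves. So by (D), $\sF$ jumps to the right
through $\sV$ at rate $v_\sF=g(\sF)-g(\sV)=K+2$. Likewise $\sW$ jumps at
rate $v_\sW=6K$. The pairs $(\sV,\sV)$, $(\sF,\sF)$, $(\sW,\sW)$ and
$(\sF,\sW)$ have no moves in the absence of signals. Take
$\kappa=\max(v_\sF,v_\sW)$ in subsection \ref{ss:prof}.

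Initially the sites are independent. Site $j$ is $\sF$, $\sW$ or $\sV$ with
probabilities $f$, $w$ and $1-f-w$, evaluated at $j/N$. Independently,
signal $i$ has density $f(x-x_0+t_i-d)$, whose support ends at $x_0-t_i$.
Let $u_0$ be the resulting mean of $\xi$. It is smooth. The marginals just
described are $\pi_{u_0(j/N)}$. Indeed $fw=0$, and each of $\sF$, $\sW$ is
the only element of $S_1\times S_2$ over a vertex of the convex hull of
$\xi(S_1\times S_2)$.

With high probability the following happen, in this order. By Lemma
\ref{l:sort}, the letters $\sW$ in $[0,\eps N]$ are packed to the right by
time $11\eps N$. No $\sF$ has yet reached the origin, because
$d=12\kappa\eps$. The packed block begins at a site $j_0+1$, where
$j_0=Nx_0+o(N)$. By the same lemma, the letters $\sF$ are packed against
this block by time $33dN$. Up to then the signals have stayed to the left
of $-2dN$, among empty sites.

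The configuration now contains an exact step
\begin{equation}\label{e:step}
\cdots\sV\,\sV\,\sF\cdots\sF\,\sW\cdots\sW\cdots
\end{equation}
with $dN/2+o(N)$ letters $\sF$, the last of them at $j_0$. We shall see
that from now on all pairs in the macroscopic interval $[-2T,2T]$ are
regular. The signals therefore evolve as TASEPs of rate $1$ throughout.

Let $\sigma_1$ be the time of move (c1) on the bond $(j_0,j_0+1)$. Let
$\sigma_2$ be the time at which the resulting gate opens. Then
\begin{equation}\label{e:times}
\sigma_i/N\to t_i\quad\text{in probability},\qquad i=1,2 .
\end{equation}
Indeed, fix a small $\delta>0$. With high probability no particle of signal
$i$ reaches $j_0$ before time $N(t_i-\delta)$. By (E1), a number of order
$N$ cross the bond before time $N(t_i+\delta)$. Whenever such a crossing is
possible, the move in question is possible with the same rate, until it has
occurred. So the probability that $k$ crossings precede it is at most
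$2^{-k}$. We apply this first for $i=1$ and then for $i=2$.

Disturbances of the step (\ref{e:step}) will spread from $j_0$ at speed at
most $1$, for a time $dN/4+o(N)$. They do not reach the ends of the two
blocks. We may therefore regard the step as infinite, and we shift $j_0$ to
$0$.

\subsection{The clock}

After (c1), the clock layer evolves autonomously, apart from the opening of
the gate. That opening affects none of its other moves. In this subsection
time is counted from $\sigma_1$.

\begin{lemma}\label{l:clock}
All pairs of the clock layer remain bulk pairs or ascents, and the gate
stays at site $0$. Moreover, for fixed $0<s_1<s_2$:
\begin{enumerate}[(a)]
\item with high probability there are $O(N^{1/3})$ ticks up to time $s_2N$,
and at each time up to $s_2N$ the layer differs from the step at
$O(N^{1/3})$ sites;
\item with high probability any two ticks in $[s_1N,s_2N]$ are at least
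$N^{5/8}$ apart;
\item the time in $[0,sN]$ during which the dial shows a given value is
$sN/4+o(N)$ in probability, uniformly in $s\le s_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The configuration always has the form
\[
\cdots\sL\,\sL\ \ \sG\ \ \underbrace{\sR\cdots\sR}_{\text{cavity}}
\ \ \sM\ \ \sR\,\sR\cdots .
\]
The cavity contains at most one token, and every letter to the right of the
wall contains $\be$ and $\ga$. To see this, follow the moves. After (c1)
the gate is emptied once by (c2). The wall is $\sM_\al$, and the following
cycle repeats for ever.
\begin{enumerate}[(1)]
\item By (c3) the wall advances, and the cavity grows by one site. By (c4)
it passes its $\al$ to the right. By (c5) it releases $\be$ into the
cavity.
\item The token walks until the gate absorbs it by (c7). The gate trades it
for an $\al$ by (c8), and releases that by (c9). The $\al$ walks until the
wall absorbs it by (c10).
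\item The wall passes the $\al$ to the right by (c4), and releases $\ga$ by
(c6).
\item Step (2) is repeated. The wall is then $\sM_\al$ again.
\end{enumerate}
No other moves at ascents are possible, except (c11). This proves the first
assertion.

Let $\tau_k$ be the time of the $k$th tick, and write
$\tau_{k+1}-\tau_k=U_k+V_k$. Here $U_k$ is the time during which the cavity
contains a token. It is the sum of two crossing times, of cavities of
lengths $\lceil k/2\rceil$ and $\lceil(k+1)/2\rceil$. A crossing time for
length $\ell$ is the time needed to reach $\ell+1$ by a symmetric random
walk which starts at $1$, is reflected there, and jumps at rate $1$ in each
allowed direction. Its mean is $\ell(\ell+1)/2$ and its variance is
$O(\ell^4)$. By the strong Markov property the $U_k$ are independent. Hence
\[
\E U_k=k^2/4+O(k),\qquad\mathbf{Var}\,U_k=O(k^4).
\]

The rest, $V_k$, is a bounded number of exponential times and of waits for
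an outer neighbour. The gate waits for $\sL_\al$, and the wall for
$\sR_{\be\ga}$. Outside the cavity, the deviations from the step are tokens
$\be$, $\ga$ and missing tokens $\al$ on the left, and tokens $\al$ on the
right. Each of these four kinds moves outwards as a TASEP and has at most
$k+1$ members. No new member is added during a wait. A block of at most
$k+1$ particles frees its rear site after at most $k+1$ successive
exponential times. Thus $\E V_k=O(k)$.

By the inequalities of Chebyshev and Markov, for each residue $\nu$ modulo
$4$,
\[
k^{-3}\sum_{j<k,\ j\equiv\nu}(\tau_{j+1}-\tau_j)\to\frac1{48},
\qquad\text{and so}\qquad k^{-3}\tau_k\to\frac1{12},
\]
in probability. This proves (a). Taking $k=\lfloor(12sN)^{1/3}\rfloor$
proves (c) for fixed $s$. Uniformity follows because occupation times are
Lipschitz in time.

With high probability, the ticks in (b) have indices between two positive
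multiples of $N^{1/3}$. By the exponential maximal inequality, a symmetric
walk covers a distance of order $N^{1/3}$ in time $N^{5/8}$ with
probability at most $C\exp(-N^{1/48}/C)$. A union bound gives (b).
\end{proof}

\subsection{The stripes}\label{ss:stripes}

The transport layer does not move before $\sigma_2$. In this subsection
time is counted from $\sigma_2$.

Define an auxiliary process by using (\ref{e:gate}) on the bond $(0,1)$,
and the two bulk rules on all other bonds, whatever the colours. In it, no
letter has both $c_1\ne0$ and $c_2\ne0$. It agrees with the transport layer
until two neighbours in the same medium carry different nonzero colours.

In the auxiliary process $\mu$ never changes, and $\eta$ is a TASEP of rate
$1$ started from a step. Label the particles from right to left and the
holes from left to right. The $k$th jump across $(0,1)$ exchanges particle
$k$ with hole $k$, and gives them opposite colours. Afterwards the colours
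are stirred. Particles $k$ and $k+1$ exchange colours at rate $1$ while
they are neighbours in the medium $\mu=1$. The same holds for holes in the
medium $\mu=0$. We construct the exchanges from Poisson processes which are
independent of $\eta$ and of the clock.

\begin{lemma}\label{l:stripes}
With high probability, up to the final time, no colour is carried more than
$N^{3/5}$ labels away from the label at which it was created, and the
auxiliary process agrees with the transport layer.
\end{lemma}

\begin{proof}
Condition on $\eta$ and on the clock. The label carrying a given colour is
then a random walk with symmetric jump rates $a_k(t)\in\{0,1\}$ between $k$
and $k+1$. Let $k_0$ be its starting label and $p_t$ its law. Following
Davies \cite{davies}, put $y_k=e^{\lambda(k-k_0)}p_t(k)$. Then
\[
\frac{d}{dt}\sum_k y_k^2
=2\sum_k a_k\big(2y_ky_{k+1}\cosh\lambda-y_k^2-y_{k+1}^2\big)
\le4(\cosh\lambda-1)\sum_k y_k^2 .
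\]
With $\lambda=\pm N^{-1/2}$ this gives
$p_t(k)\le C\exp(-|k-k_0|/\sqrt N)$ for $t\le NT$. The expected number of
jumps out of the set $\{|k-k_0|\le N^{3/5}\}$ is therefore at most
$CN\exp(-N^{1/10})$. A union bound over the $O(N)$ colours proves the first
claim.

By (E2), with high probability $|J(t)-t/4|\le N^{3/5}$ for all $t\le NT$.
Between the creation of two different nonzero colours on the same side lies
a complete interval between ticks, in which the colour is $0$. By
(\ref{e:times}), the clock has already run for time $dN/8+o(N)$ when the
gate opens. So Lemma \ref{l:clock}(b) applies to this interval, and the two
labels differ by at least $N^{5/8}/4-2N^{3/5}$. For large $N$ this exceeds
$2N^{3/5}+1$. By the first claim the two colours never sit on consecutive
labels, and hence never on neighbouring sites.
\end{proof}

We next count the colours. Apply the bound on $J$ to each of the
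$O(N^{1/3})$ intervals between ticks. The total error is
$O(N^{1/3+3/5})=o(N)$. By Lemma \ref{l:clock}(c), each of the colours
$(1,0)$ and $(0,1)$ is given to $sN/16+o(N)$ of the $sN/4+o(N)$ particles
which cross up to time $sN$. This holds uniformly in $s$.

Thus, in any range of consecutive labels that have crossed, each of these
colours was given to one quarter of the labels, up to an error $o(N)$. By
Lemma \ref{l:stripes}, stirring changes these counts by $O(N^{3/5})$. The
particles in an interval of sites have consecutive labels, and so do the
holes. Combining this with (E1) and (\ref{e:times}), we find that in the
cone $\mathcal C$ the density of $\eta$ converges to (\ref{e:fan}). The
densities of $c_1$ and $c_2$ both converge to
\begin{equation}\label{e:colours}
\rho/4\quad\text{for }x>x_0,\qquad\qquad-(1-\rho)/4\quad\text{for }x<x_0 .
\end{equation}

\subsection{End of proof of Theorem \ref{t:main}}

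Up to time $t_2$, and outside $\mathcal C$ afterwards, the densities of
$\sF$, $\sW$ and the two signals converge by (E1). The signals converge in
$\mathcal C$ as well. The clock changes no limiting density, by Lemma
\ref{l:clock}(a). Together with subsection \ref{ss:stripes}, this shows
that the hydrodynamic limit $u$ exists on $[0,T]$.

For $t<t_2$, denote the densities of $\sF$ and $\sW$ again by $f$ and $w$.
They are weak solutions of the scalar laws with fluxes $v_\sF f(1-f)$ and
$v_\sW w(1-w)$. For $f$ this holds across $x_0$ too, since the flux
vanishes there. As $fw=0$ almost everywhere, formula (\ref{e:flux}) reduces
(\ref{e:euler}) to these two laws and the two laws of the signals. For
small $t$ all four solutions are smooth. This proves (i).

We compute $\pi_u$ at a point of $\mathcal C$ with $x\ne x_0$. The density
of $\sV$ is zero. By maximality of the entropy, the layers and the signals
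are independent. The medium is deterministic and $\eta$ has mean $\rho$.

Let $x>x_0$. By (\ref{e:colours}) and maximality of the entropy, the
variables $c_1,c_2$ are independent given $\eta=1$, and each has
conditional mean $1/4$. By (\ref{e:g0}), the transport potential has
conditional mean $1-32/16=-1$ on particles and $0$ on holes. For $x<x_0$
the same computation gives $1$ on particles and $32/16=2$ on holes. In both
cases the difference is $-1$, and (\ref{e:flux}) yields
\[
\Phi_\eta(u)=\cov_{\pi_u}(\eta,g)=-\rho(1-\rho).
\]
Consequently, in $\mathcal C$,
\[
\pt\rho+\px\Phi_\eta(u)=2\,\pt\rho=\frac{x-x_0}{(t-t_2)^2},
\]
which vanishes on no nonempty open set. This proves (ii). The letters
mentioned in the remark after the theorem are those with $c_1c_2\ne0$.

For the second model the analysis is the same, but all colours are zero. In
$\mathcal C$, formula (\ref{e:flux}) now gives $\Phi_\eta(u)=\rho(1-\rho)$.
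Apart from $\eta$ and the signals, all densities are constant in time there
and have zero flux. Hence (\ref{e:euler}) holds weakly on all of $[0,T]$.
This proves (iii). \qed

\section{Undecidability}\label{s:undec}

By Theorem \ref{t:main}(iii), the flux and the entropy do not determine
whether the Euler equations hold after shocks. We now show that no
computable criterion in terms of the rates determines it either.

A \emph{two-counter machine} is a finite program acting on two nonnegative
integers $n_1,n_2$, both initially zero. It can increase a counter, test it
for zero, and decrease it if it is positive. No algorithm decides whether
such a machine halts \cite{minsky}.

\begin{theorem}\label{t:undec}
To every two-counter machine one can effectively associate a model
satisfying (A)--(D), with $n=23$ and integer rates, together with an
explicit $C^\infty$ profile and a rational time $T$, such that the
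following holds. The hydrodynamic limit exists on $[0,T]$, and it is a weak
solution of (\ref{e:euler}) if and only if the machine halts.
\end{theorem}

\begin{proof}
Add three more copies of the clock layer, called \emph{registers} $0$, $1$
and $2$. The gates of register $0$ carry, in addition, the state of a
finite automaton. Ranks and potentials are summed over the layers, and
regular pairs are defined as before. The states $\sF$ and $\sW$ have
$\sL_\al$ and $\sR_{\be\ga}$, respectively, in every register. We make four
changes in the moves at ascents.
\begin{enumerate}[(1)]
\item Move (c1) is made simultaneously in the clock and the three
registers.
\item In a register, (c9) needs the permission of the automaton. Moves (c7)
and (c9) update the state of the automaton. This is a nearest neighbour
rule, since all four gates stay at site $0$.
\item In registers $1$ and $2$, move (c5) is replaced by
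$(\sR_\emptyset,\sM'_{\be\ga})\to(\sR_\ga,\sM_\be)$ whenever register $0$
also has a wall at the right site.
\item In (\ref{e:gate}) the colour is $0$ if the automaton is in its
halting state.
\end{enumerate}
These moves are conservative and lead from ascents to ascents. Lemmas
\ref{l:complete} and \ref{l:irred} therefore give a model satisfying
(A)--(D). Choose the profile and $T$ as before, using fixed explicit bump
functions. All these constructions are effective.

Let $\ell_i$ be the length of the cavity of register $i$. At the start, the
automaton lets each register run until its second tick. Then
$\ell_0=\ell_1=\ell_2=1$. To \emph{call} register $i$, it permits (c9) in
that register twice and waits for the two ticks. This takes an almost
surely finite time and increases $\ell_i$ by one. For $i=1,2$, the first
token returned is $\ga$ exactly when $\ell_i=\ell_0$ after the increase.

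Represent the counters by $n_i=\ell_i-\ell_0$. To increase $n_1$, call
register $1$. To decrease it, call registers $0$ and $2$. To test it, call
registers $0$, $2$ and $1$ in this order, and read the first token of the
last call. The operations on $n_2$ are symmetric. In this way the automaton
runs the given machine.

The registers do not influence the clock. By the crossing time estimates in
the proof of Lemma \ref{l:clock}, with high probability they make
$O(N^{1/3})$ ticks up to time $NT$. So they change no limiting density.

If the machine never halts, the proof of Theorem \ref{t:main}(ii) applies
unchanged. If it halts, the automaton reaches its halting state after an
almost surely finite time, counted from $\sigma_1$. For the infinite step,
the law of this time does not depend on $N$. By (\ref{e:times}), with high
probability the automaton halts before the gate of the clock opens. No
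colour is then emitted, and the proof of Theorem \ref{t:main}(iii) applies.
\end{proof}

\end{document}
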